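\documentclass[11pt]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conbod}{\mathcal{K}^n}
\newcommand{\vol}{\text{\rm Vol}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Weighted Blaschke-Santal\'o Inequality]{Weighted Blaschke-Santal\'o Inequality \\ and Transport Maps Preserving Polarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

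\begin{document}

\begin{abstract}
The weighted Brunn-Minkowski theory asks which theorems about volume survive when volume is replaced by a measure. We prove that the Blaschke-Santal\'o inequality is one of them: for every even, log-concave measure $\mu$ on $\R^n$ and every symmetric convex body $K$,
$$\mu(K)\,\mu(K^\circ)\leq \mu(B_2^n)^2.$$
This answers a question raised by Cordero-Erausquin in 2002. We deduce it from a transport theorem: up to an arbitrarily small error, $\mu$ can be pushed below the multiple of Lebesgue measure that gives the same mass to $B_2^n$, by a map sending polar pairs of sets to polar pairs. Inside the ball this yields an analogue of Caffarelli's contraction theorem: every log-concave probability measure on the open unit ball is the image of the uniform measure under a contraction of the hyperbolic metric. We also obtain a functional inequality, a dimension-free stability estimate, and a strengthening for random polytopes.
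\end{abstract}

\maketitle

\section{Introduction}
We work in $\R^n$ with its standard inner product, and write $\conbod_0$ for the family of compact, convex sets having the origin as an interior point. Such a body $K$ is \textit{symmetric} when $K=-K$. Its support function is $h_K(u)=\max_{x\in K}\ip{x}{u}$ and its Minkowski functional is $\|x\|_K=\inf\{r>0:x\in rK\}$. The closed Euclidean unit ball is $B=B_2^n$, its boundary is $\s^{n-1}$, and $\kappa_n=\vol_n(B)$. The \textit{polar} of a set $K\subset\R^n$ is
$$K^\circ=\{y\in\R^n:\ip{x}{y}\leq 1 \text{ for all } x\in K\},$$
and we call $(K,L)$ a \textit{polar pair} if $L\subset K^\circ$. The Blaschke-Santal\'o inequality \cite{San49} (see \cite[Section 10.5]{Sh1}) asserts that
\begin{equation}
\label{eq:santalo}
\vol_n(K)\,\vol_n(K^\circ)\leq \kappa_n^2
\end{equation}
for every $K\in\conbod_0$ whose centroid is the origin, and in particular for every symmetric $K$. It is one of the basic affine inequalities of the Brunn-Minkowski theory.

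A locally finite Borel measure $\mu$ is \textit{log-concave} if
$$\mu((1-t)K+tL)\geq\mu(K)^{1-t}\mu(L)^t$$
for all compact $K,L$ and all $t\in(0,1)$. By the theorems of Pr\'ekopa and Borell \cite{Bor75}, a nonzero measure is log-concave exactly when it has a density $e^{-V}$ on the affine hull of its support, where $V$ is convex with values in $(-\infty,\infty]$. The words \textit{with density} will mean that this affine hull is $\R^n$.

Kryvonos and Langharst \cite{KL23} gave the name \textit{weighted Brunn-Minkowski theory} to the program of carrying the central theorems of convexity from volume to measures. Much of this program is now in place. Minkowski's existence theorem has weighted versions \cite{HXZ21,KL23,LLT24,GAL19}, as do Zhang's projection inequality \cite{LRZ22} and the solution of the Busemann-Petty problem \cite{Zv05}. The dimensional Brunn-Minkowski inequality for symmetric bodies was proved for the Gaussian measure in \cite{EM21}, and for rotationally invariant, log-concave measures in \cite{CR23}. For all even, log-concave measures it follows from the logarithmic Brunn-Minkowski inequality, a proof of which is given in the recent preprint \cite{OAI26}. The corresponding question about polarity was asked by Cordero-Erausquin \cite{CE02}.

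\begin{question}
\label{q:main}
Let $\mu$ be an even, log-concave measure on $\R^n$ and let $K\in\conbod_0$ be symmetric. Is it true that
$$\mu(K)\,\mu(K^\circ)\leq\mu(B)^2\,?$$
\end{question}

No relation between $\mu$ and the Euclidean structure is assumed here. For instance, when $\mu$ is volume restricted to a symmetric convex body $T$, the inequality reads
$$\vol_n(K\cap T)\,\vol_n(K^\circ\cap T)\leq\vol_n(B\cap T)^2.$$
Using complex interpolation, Cordero-Erausquin answered the question for circled bodies and measures in $\mathbb{C}^n$. Fradelizi and Meyer \cite{FM07} answered it when $\mu$ and $K$ are both unconditional, and when $\mu$ is rotationally invariant; see \cite{FGSZ24} for further results under symmetry assumptions on $\mu$. For general $\mu$, the closest result is due to Klartag \cite{Kla07}. He combined Caffarelli's contraction theorem \cite{Caf00} with the functional Santal\'o inequality of Ball \cite{Ball86} to show that
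\begin{equation}
\label{eq:klartag}
\int e^{-\psi}d\mu\int e^{-\psi^*}d\mu\leq\left(\int e^{-|x|^2/2}d\mu\right)^2
\end{equation}
for every even function $\psi$ with Legendre transform $\psi^*$. For sets, this gives the desired bound only up to a factor depending on the dimension. Related weighted inequalities appear in \cite{CKLR24,Fat18}. We also note that the logarithmic Brunn-Minkowski inequality points the wrong way for this purpose: since $h_Kh_{K^\circ}\geq1$ on $\s^{n-1}$, the logarithmic mean of $K$ and $K^\circ$ contains $B$. To the best of our knowledge, Question~\ref{q:main} has remained open.

We answer it affirmatively, and with less symmetry. Call a closed subgroup $G$ of $O(n)$ \textit{centering} if the origin is the only point fixed by all of its elements. Examples are $\{\pm I\}$ and the symmetry group of a regular simplex. We use the convention $0\cdot\infty=0$.

\begin{theorem}[Weighted Blaschke-Santal\'o Inequality]
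\label{t:santalo}
Let $G$ be a centering group and let $\mu$ be a $G$-invariant, log-concave measure on $\R^n$. Then every polar pair $(K,L)$ of $G$-invariant Borel sets satisfies
$$\mu(K)\,\mu(L)\leq\mu(B)^2.$$
If $\mu$ has density $e^{-V}$ with $V:\R^n\to\R$ strictly convex, and $K\in\conbod_0$ is $G$-invariant, then $\mu(K)\mu(K^\circ)=\mu(B)^2$ if, and only if, $K=B$.
\end{theorem}

The theorem follows from a comparison between $\mu$ and volume which involves all polar pairs at once.

\begin{theorem}[Transport Preserving Polarity]
\label{t:transport}
Let $G$ be a centering group and let $\mu$ be a $G$-invariant, log-concave measure with density, normalized so that $\mu(B)=\kappa_n$. For every $R\geq1$ and $\epsilon>0$, there exist a smooth, injective map $\Phi:\R^n\to\R^n$ commuting with $G$, and a function $\lambda:\R^n\to(0,1]$, with the following properties.
\begin{enumerate}
\item For all $x,y\in\R^n$,
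$$1-\ip{\Phi(x)}{\Phi(y)}\geq\lambda(x)\lambda(y)\left(1-\ip{x}{y}\right),$$
with equality when $x=y$.
\item For every Borel set $A\subset RB$, one has $\mu(A)\leq\vol_n(\Phi(A))+\epsilon$.
\end{enumerate}
\end{theorem}

By the first property, $\Phi$ sends polar pairs to polar pairs and maps $rB$ into itself for every $r\geq1$. This property also has a metric meaning. In the Klein model, the hyperbolic distance on the open unit ball is given by
\begin{equation}
\label{eq:klein}
\cosh d_H(x,y)=\frac{1-\ip{x}{y}}{\sqrt{(1-|x|^2)(1-|y|^2)}},
\end{equation}
so $\Phi$ expands $d_H$. Inside the ball, neither symmetry nor an error term is needed, and we obtain a counterpart of Caffarelli's theorem in which the uniform measure on $B$ takes the place of the Gaussian.

\begin{theorem}[Contraction Theorem for the Ball]
\label{t:contraction}
Let $\nu$ be a log-concave probability measure concentrated on the open unit ball. Then $\nu$ is the image of the uniform probability measure on the ball under a map that is $1$-Lipschitz with respect to $d_H$.
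\end{theorem}

The plan of transporting the weight away and then applying an unweighted Santal\'o inequality is Klartag's \cite{Kla07}. The idea of building a contraction from a diffusion that preserves log-concavity is due to Kim and Milman \cite{KM12}. We add two ingredients. The first is that vector fields of the form $\nabla U-\ip{x}{\nabla U}x$, with $U$ convex, preserve polarity. This leads to the operator
$$\LL f=\operatorname{div}\left((I-x\otimes x)\nabla f\right),$$
whose semigroup on $B$ turns out to preserve log-concavity. However, $\LL$ is not elliptic outside of the ball, and part of $K$ or of $K^\circ$ lies there unless $K=B$. The second ingredient handles this region: if the evolving potential is extended by the envelope of its tangent planes, then the resulting density is a supersolution on all of $\R^n$.

The rest of the paper has four sections. Section~\ref{s:ball} studies the evolution on $B$ and proves Theorem~\ref{t:contraction}. Section~\ref{s:extension} extends the evolution and proves Theorem~\ref{t:transport}. In Section~\ref{s:santalo} we prove Theorem~\ref{t:santalo}, together with a stability estimate, a functional form generalizing \eqref{eq:klartag}, and versions for some measures that are not log-concave. Section~\ref{s:app} gives applications to random polytopes and to affine surface area.

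\section{Evolution of Log-Concave Densities and the Contraction Theorem}
\label{s:ball}
For symmetric matrices we write $M:N=\operatorname{tr}(MN)$. Set $a_x=I-x\otimes x$. We use the same symbol for the bilinear form
$$a_x(p,q)=\ip{p}{q}-\ip{x}{p}\ip{x}{q},$$
which is positive semi-definite exactly when $x\in B$. With this notation,
\begin{equation}
\label{eq:L}
\LL f=\operatorname{div}(a_x\nabla f)=a_x:\nabla^2f-(n+1)\ip{x}{\nabla f}.
\end{equation}
For a function $U(t,x)=U_t(x)$ we set
$$\RR[U]=\partial_tU-\LL U+a_x(\nabla U,\nabla U),$$
so that $(\partial_t-\LL)e^{-U}=-e^{-U}\RR[U]$ when $U$ is smooth. Subscripts $t$ always indicate time and never a derivative. We begin by observing that $\LL$ obeys a minimum principle on $B$ without any boundary condition.

\begin{lemma}
\label{l:min}
Let $f$ be defined near a point $y\in B$ and have a second order Taylor expansion at $y$. If $y$ is a local minimum point of $f|_B$, then
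$$a_y\nabla f(y)=0,\qquad \ip{y}{\nabla f(y)}\leq0,\qquad \LL f(y)\geq0.$$
\end{lemma}
\begin{proof}
If $|y|<1$, then $\nabla f(y)=0$ and $\nabla^2f(y)$ is positive semi-definite, and the claims follow. Let $|y|=1$. The tangential derivatives of $f$ vanish at $y$ and its inward derivative is non-negative, which gives the first two claims. For a unit vector $u\perp y$, expanding $f(y\cos s+u\sin s)$ at $s=0$ gives $\ip{\nabla^2f(y)u}{u}\geq\ip{y}{\nabla f(y)}$. Summing over an orthonormal basis of $y^\perp$, we find $a_y:\nabla^2f(y)\geq(n-1)\ip{y}{\nabla f(y)}$. Hence $\LL f(y)\geq-2\ip{y}{\nabla f(y)}\geq0$.
\end{proof}

We shall only run the evolution on polynomials. It is then a linear ordinary differential equation, and no regularity theory is required.

\begin{definition}
A polynomial $\phi$ is \textit{admissible} if it is positive on $B$, the Hessian of $-\log\phi$ is positive definite at every point of $B$, and $\int_B\phi\,dx=\kappa_n$.
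\end{definition}

\begin{remark}
\label{r:approx}
Let $\psi=e^{-W}$, where $W$ is smooth on $\R^n$ with positive definite Hessian, and suppose $\int_B\psi\,dx=\kappa_n$. By the Weierstrass theorem, $\psi$ is a limit of polynomials in $C^2(B)$. After normalization, all but finitely many of them are admissible. If $\psi$ is invariant under a closed subgroup of $O(n)$, we may average over the group and take the polynomials invariant as well.
\end{remark}

\begin{proposition}
\label{p:evolution}
Let $\phi_0$ be admissible and set $\phi_t=e^{t\LL}\phi_0$. Then $\phi_t$ is admissible for every $t\geq0$, it has all of the orthogonal symmetries of $\phi_0$, and $\phi_t\to1$ uniformly on $B$ as $t\to\infty$. The potential $V_t=-\log\phi_t$ satisfies
\begin{equation}
\label{eq:V}
\partial_tV=\LL V-a_x(\nabla V,\nabla V)\qquad\text{on }[0,\infty)\times B.
\end{equation}
\end{proposition}
\begin{proof}
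The operator $\LL$ commutes with $O(n)$ and preserves the finite-dimensional space of polynomials of degree at most $\deg\phi_0$. Since $a_xx=0$ on $\s^{n-1}$, the divergence theorem gives
$$\int_Bf\,\LL g\,dx=-\int_Ba_x(\nabla f,\nabla g)\,dx.$$
Thus, on that space, $\LL$ is self-adjoint and non-positive, and its kernel consists of the constants. It follows that $\int_B\phi_t\,dx=\kappa_n$ for all $t$ and that $\phi_t\to1$.

For positivity and convexity we use a standard device (compare \cite{Ham86}). If $g(t,z)$ is smooth and $z$ ranges over a compact set, then $m(t)=\min_zg(t,z)$ is locally Lipschitz. At each $t>0$ where $m$ is differentiable, $m'(t)=\partial_tg(t,z)$ for any minimizing $z$, because $g(\cdot,z)-m$ has a minimum at $t$. With $g=\phi_t(z)$ and $z\in B$, Lemma~\ref{l:min} shows that $\min_B\phi_t$ is non-decreasing. So $\phi_t>0$ on $B$, the function $V$ is smooth near $[0,\infty)\times B$, and \eqref{eq:V} holds.

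Fix $e\in\s^{n-1}$ and let $w=\partial_e^2V$ and $H=\nabla^2V$. In terms of the Euler operator $\mathcal{E}=\ip{x}{\nabla}$, one has
$$\LL=\Delta-\mathcal{E}^2-n\mathcal{E},\qquad a_x(\nabla V,\nabla V)=|\nabla V|^2-(\mathcal{E}V)^2,\qquad \partial_e^2\mathcal{E}=(\mathcal{E}+2)\partial_e^2.$$
Differentiating \eqref{eq:V} twice in the direction $e$ therefore gives
\begin{equation}
\label{eq:w}
\begin{split}
\partial_tw={}&\LL w-4\ip{x}{\nabla w}-2a_x(\nabla V,\nabla w)+(4\mathcal{E}V-2n-4)w\\
&-2|He|^2+2\left(\partial_e\mathcal{E}V\right)^2.
\end{split}
\end{equation}
Now let $m(t)$ be the minimum of $\partial_e^2V_t(y)$ over $(y,e)\in B\times\s^{n-1}$. At a minimizing pair, $He=m(t)e$. By Lemma~\ref{l:min}, the first two terms on the right-hand side of \eqref{eq:w} are non-negative there, and the third vanishes. Consequently, for almost every $t$ in a bounded interval,
$$m'\geq(4\mathcal{E}V-2n-4-2m)\,m\geq-C|m|,$$
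where $C$ depends on the interval. Since $m(0)>0$, Gronwall's inequality yields $m(t)\geq m(0)e^{-Ct}>0$.
\end{proof}

We next describe the flows that preserve polarity. For an affine function $U$, the vector field $a_x\nabla U$ generates hyperbolic translations, which are projective maps commuting with polarity. For convex $U$, this invariance becomes an inequality.

\begin{lemma}
\label{l:flow}
Let $D$ be either $B$ or $\R^n$. Suppose that $U_t$ is convex on $D$ for $0\leq t\leq T$, that $U$ and its spatial derivatives of all orders are jointly continuous, and that $\partial_tU$ exists and is locally bounded. Let $x_t,y_t\in D$ be solutions of
\begin{equation}
\label{eq:ode}
\dot x=a_x\nabla U_t(x),
\end{equation}
and set $\lambda_t(x_0)=\exp\left(-\int_0^t\ip{x_s}{\nabla U_s(x_s)}\,ds\right)$. Then
\begin{equation}
\label{eq:polar}
1-\ip{x_t}{y_t}\geq\lambda_t(x_0)\lambda_t(y_0)\left(1-\ip{x_0}{y_0}\right),
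\end{equation}
with equality if $x_0=y_0$. Moreover, the Jacobian determinant $J_t$ of the map $x_0\mapsto x_t$ satisfies
\begin{equation}
\label{eq:jacobian}
\frac{d}{dt}\left(e^{-U_t(x_t)}J_t\right)=-\RR[U](t,x_t)\,e^{-U_t(x_t)}J_t.
\end{equation}
\end{lemma}
\begin{proof}
Write $x=x_t$, $y=y_t$, $p=\nabla U_t(x)$ and $q=\nabla U_t(y)$. Then
\begin{align*}
\frac{d}{dt}\left(1-\ip{x}{y}\right)&=-\ip{p}{y}-\ip{q}{x}+\left(\ip{p}{x}+\ip{q}{y}\right)\ip{x}{y}\\
&=\ip{p-q}{x-y}-\left(\ip{p}{x}+\ip{q}{y}\right)\left(1-\ip{x}{y}\right).
\end{align*}
The term $\ip{p-q}{x-y}$ is non-negative by convexity, and it is zero if $x=y$. Integrating gives \eqref{eq:polar}. For \eqref{eq:jacobian}, use $\dot J_t=\LL U_t(x_t)J_t$ and $\frac{d}{dt}U_t(x_t)=\partial_tU+a_x(\nabla U,\nabla U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:contraction}]
Let $\sigma$ be the uniform probability measure on $B$. Convolving $\nu$ with a Gaussian of small variance $\tau$, and multiplying by $e^{-\tau|x|^2}$ and a constant, produces a function as in Remark~\ref{r:approx}. Hence there are admissible polynomials $\phi^{(k)}$ such that $\phi^{(k)}d\sigma\to\nu$ weakly.

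Fix $k$ and run the evolution from $\phi_0=\phi^{(k)}$. The field $a_x\nabla V_t$ is smooth and tangent to $\s^{n-1}$, so it generates diffeomorphisms $\Phi_t$ of $B$. Since $\RR[V]=0$, Equation~\eqref{eq:jacobian} says that $\Phi_t$ pushes $\phi_0\,d\sigma$ forward to $\phi_t\,d\sigma$. By \eqref{eq:klein} and \eqref{eq:polar}, the inverse of $\Phi_t$ is $1$-Lipschitz for $d_H$. Choose $t$ with $\int|\phi_t-1|\,d\sigma\leq1/k$ and set $\Psi_k=\Phi_t^{-1}$. The images of $\sigma$ under $\Psi_k$ then converge weakly to $\nu$.

Take $r<1$ such that the open ball $D_r$ of radius $r$ has measure greater than $1/2$ for both $\sigma$ and $\nu$. For large $k$ we have $\sigma(\Psi_k^{-1}(D_r))>1/2$, so $\Psi_k(D_r)$ meets $D_r$. By the Arzel\`a-Ascoli theorem in hyperbolic space, a subsequence of $\Psi_k$ converges locally uniformly on the open ball to a $1$-Lipschitz map. By dominated convergence, this map sends $\sigma$ to $\nu$.
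\end{proof}

\begin{remark}
For $n\geq2$, the Euclidean metric cannot replace $d_H$. Let $\nu$ be uniform on a diameter. Under a Euclidean contraction sending $\sigma$ to $\nu$, the two end segments of length $\epsilon$ would have preimages of $\sigma$-measure $\epsilon/2$, at distance at least $2-2\epsilon$ from each other. Each preimage would then lie in a cap of height $4\epsilon$, and such a cap has measure $O(\epsilon^{(n+1)/2})$.
\end{remark}

\section{Extension of the Evolution Beyond the Ball}
\label{s:extension}
In this section, $\phi_0$ is admissible and $V_t$ is the potential from Proposition~\ref{p:evolution}. We extend $V_t$ to $\R^n$ by the envelope of its tangent planes:
\begin{equation}
\label{eq:U}
U_t(x)=\max_{y\in B}\ell_{t,y}(x),\qquad \ell_{t,y}(x)=V_t(y)+\ip{\nabla V_t(y)}{x-y}.
\end{equation}
The function $U_t$ is convex and agrees with $V_t$ on $B$. The function $U$ is locally Lipschitz in $(t,x)$, and $\nabla U$ is bounded on $[0,T]\times\R^n$ for each $T$.

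We recall Aleksandrov's theorem \cite[Section 6.4]{EG}. The distributional Hessian $D^2U_t$ of the convex function $U_t$ is a measure with values in the positive semi-definite matrices. At almost every $x$, the function $U_t$ has a second order Taylor expansion, and the matrix $\nabla^2U_t(x)$ of this expansion is the density of the absolutely continuous part of $D^2U_t$.

Our goal is the inequality $\RR[U]\leq0$. Envelopes are known to inherit one-sided inequalities from degenerate elliptic equations \cite{ALL97}, but here $a_x$ has a negative eigenvalue outside of $B$. We must therefore use the particular form of $a_x$. We first treat the points where $U_t$ is twice differentiable.

\begin{lemma}
\label{l:pointwise}
Fix $t\geq0$ and suppose that $U_t$ has a second order Taylor expansion at $x$. Then $\partial_tU$ exists at $(t,x)$, and at this point
$$\partial_tU\leq a_x:\nabla^2U-(n+1)\ip{x}{\nabla U}-a_x(\nabla U,\nabla U).$$
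\end{lemma}
\begin{proof}
Let $y$ be a maximizer in \eqref{eq:U}, and set
$$d=x-y,\qquad p=\nabla V_t(y),\qquad H=\nabla^2V_t(y),\qquad M=\nabla^2U_t(x).$$
Since $\ell_{t,y}$ supports $U_t$ at $x$, we have $\nabla U_t(x)=p$. The map $\nabla V_t$ is injective on $B$, so the maximizer is unique. By the usual rule for differentiating a maximum over a compact set, $\partial_tU(t,x)$ exists and equals $\partial_t\ell_{t,y}(x)$. With the vector $d$ now held fixed, define $g=V+\partial_dV$. Then
\begin{equation}
\label{eq:dt}
\partial_tU(t,x)=\partial_tg(t,y).
\end{equation}

The affine function $\ell_{t,y}$ touches the convex function $U_t$ from below at both $y$ and $x$, and hence along the whole segment between them. It follows that $\ip{Md}{d}=0$. As $M$ is positive semi-definite, $Md=0$, and so
\begin{equation}
\label{eq:axay}
a_x:M=a_y:M.
\end{equation}

Next, consider $f(z)=U_t(z+d)-g_t(z)$. For $z\in B$ we have $g_t(z)=\ell_{t,z}(z+d)$. Thus $f\geq0$ on $B$, and $f(y)=0$. Moreover, $\nabla f(y)=-Hd$. Lemma~\ref{l:min}, combined with \eqref{eq:axay}, gives
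\begin{equation}
\label{eq:three}
a_yHd=0,\qquad\ip{y}{Hd}\geq0,\qquad \LL g_t(y)\leq a_x:M-(n+1)\ip{y}{p}.
\end{equation}

It remains to compute $\partial_tg$. At the point $y$, Equation~\eqref{eq:L} yields
\begin{align*}
\partial_d\LL V&=\LL\partial_dV-2\ip{y}{Hd}-(n+1)\ip{p}{d},\\
\partial_d\big(a(\nabla V,\nabla V)\big)&=2a_y(p,Hd)-2\ip{p}{y}\ip{p}{d}.
\end{align*}
The term $a_y(p,Hd)$ vanishes by \eqref{eq:three}. Also, since $x=y+d$,
$$a_x(p,p)=a_y(p,p)-2\ip{p}{y}\ip{p}{d}-\ip{p}{d}^2.$$
Applying $1+\partial_d$ to \eqref{eq:V}, we therefore obtain
$$\partial_tg(t,y)=\LL g_t(y)-(n+1)\ip{p}{d}-a_x(p,p)-2\ip{y}{Hd}-\ip{p}{d}^2.$$
The last two terms are non-positive. Together with \eqref{eq:dt} and \eqref{eq:three}, this proves the claim.
\end{proof}

The function $U_t$ may have ridges outside of the ball. They contribute with the correct sign, because each of them is tangent to a hyperplane meeting $B$.

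\begin{lemma}
\label{l:ridge}
For every $t\geq0$, the signed measure $a_x:D^2U_t$ is non-negative. Consequently, $a_x:D^2U_t\geq(a_x:\nabla^2U_t)\,dx$.
\end{lemma}
\begin{proof}
Take distinct points $y_1,\dots,y_k\in B$, and set $\ell_i=\ell_{t,y_i}$, $p_i=\nabla V_t(y_i)$ and $P=\max_i\ell_i$. The distributional Hessian of the piecewise affine function $P$ is
$$D^2P=\sum_{i<j}\frac{(p_i-p_j)\otimes(p_i-p_j)}{|p_i-p_j|}\,\mathcal{H}^{n-1}\big|_{\Sigma_{ij}},\qquad\Sigma_{ij}=\{P=\ell_i=\ell_j\}.$$
By the convexity of $V_t$, the function $\ell_i-\ell_j$ is non-negative at $y_i$ and non-positive at $y_j$. So it vanishes at some $z\in[y_i,y_j]\subset B$. For $x\in\Sigma_{ij}$ we then have $\ip{p_i-p_j}{x}=\ip{p_i-p_j}{z}$, and hence
$$a_x(p_i-p_j,p_i-p_j)=a_z(p_i-p_j,p_i-p_j)\geq0.$$
Thus $a_x:D^2P\geq0$. As the points $y_i$ become dense in $B$, the functions $P$ converge locally uniformly to $U_t$, and the first assertion follows. The second holds because the singular part of a non-negative measure is non-negative.
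\end{proof}

In order to apply Lemma~\ref{l:flow}, we smooth $U$ in the space variable. Let $\eta_\delta\geq0$ be a smooth, radial function supported in $\delta B$ with integral one, and set $U^\delta_t=U_t*\eta_\delta$. For each $t$, the derivative $\partial_tU(t,\cdot)$ exists almost everywhere by Lemma~\ref{l:pointwise}. By dominated convergence, $\partial_tU^\delta=(\partial_tU)*\eta_\delta$ everywhere. So $U^\delta$ satisfies the hypotheses of Lemma~\ref{l:flow} with $D=\R^n$.

\begin{proposition}
\label{p:super}
For all $T,R>0$, the positive part of $\RR[U^\delta]$ tends to zero in $L^1([0,T]\times RB)$ as $\delta\to0$.
\end{proposition}
\begin{proof}
Let $b=(n+1)\ip{x}{\nabla U}+a_x(\nabla U,\nabla U)$, and let $b^\delta$ be the same expression formed with $U^\delta$. By Lemmas~\ref{l:pointwise} and \ref{l:ridge}, for each $t$ one has
$$(\partial_tU+b)\,dx\leq a:D^2U_t$$
as measures on $\R^n$. Convolving with $\eta_\delta$, we find
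$$\RR[U^\delta]\leq\left[(a:D^2U_t)*\eta_\delta-a:\nabla^2U_t^\delta\right]+\left[b^\delta-b*\eta_\delta\right].$$
For $\delta\leq1$ and $x\in RB$, the first bracket equals
$$\int\eta_\delta(x-z)\,(a_z-a_x):dD^2U_t(z).$$
Since $D^2U_t$ is positive semi-definite, this is at most $C\delta\,(\Delta U_t*\eta_\delta)(x)$, with $C$ depending only on $n$ and $R$. The mass of the measure $\Delta U_t$ on $(R+1)B$ is bounded uniformly for $t\in[0,T]$, as one sees by integrating by parts against a cutoff function and using the bound on $\nabla U$. The first bracket therefore contributes $O(\delta)$. The second bracket is uniformly bounded on $[0,T]\times RB$ and tends to zero almost everywhere, so it tends to zero in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:transport}]
Let $\phi$ be the log-concave density of $\mu$. It is locally bounded. We make three choices in turn.

First, we choose $\phi_0$. Convolve $\phi\,\chi_{RB}$ with a Gaussian of variance $\tau$, multiply by $e^{-\tau|x|^2}$, and normalize the integral over $B$ to be $\kappa_n$. The result is a $G$-invariant function $\psi=e^{-W}$ as in Remark~\ref{r:approx}, and $\psi\to\phi$ in $L^1(RB)$ as $\tau\to0$. For fixed $\tau$, let $G$-invariant admissible polynomials $\phi_0$ tend to $\psi$ in $C^2(B)$. Then, uniformly in $x\in RB$ and $y\in B$,
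$$\ell_{0,y}(x)=W(y)+\ip{\nabla W(y)}{x-y}+o(1)\leq W(x)+o(1).$$
We can thus fix a $G$-invariant admissible $\phi_0$ for which
\begin{equation}
\label{eq:first}
\int_{RB}\left(\phi-e^{-U_0}\right)_+dx\leq\frac{\epsilon}{4}.
\end{equation}

Second, by Proposition~\ref{p:evolution}, we fix $T$ such that
\begin{equation}
\label{eq:second}
|\phi_T(0)-1|\,\vol_n(RB)\leq\frac{\epsilon}{4}.
\end{equation}
The functions $V_t$, $U_t$ and $U_t^\delta$ are all $G$-invariant. As $G$ is centering, the gradients of $V_t$ and $U_t^\delta$ vanish at the origin. Hence $U_t\geq\ell_{t,0}=V_t(0)$, and by convexity and averaging,
\begin{equation}
\label{eq:centered}
\ip{x}{\nabla U_t^\delta(x)}\geq0,\qquad e^{-U^\delta_t(x)}\leq\phi_t(0)\qquad\text{for all }x\in\R^n.
\end{equation}

Third, by Proposition~\ref{p:super} and \eqref{eq:centered}, we fix $\delta$ such that
\begin{equation}
\label{eq:third}
\int_{RB}\left|e^{-U_0}-e^{-U_0^\delta}\right|dx+\int_0^T\int_{RB}\RR[U^\delta]_+\,e^{-U^\delta}dx\,dt\leq\frac{\epsilon}{2}.
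\end{equation}

Let $\Phi_t$ be the flow of \eqref{eq:ode} for the potential $U^\delta$. By \eqref{eq:centered}, $\lambda_t\leq1$. The equality case of \eqref{eq:polar} reads
$$1-|\Phi_t(x)|^2=\lambda_t(x)^2(1-|x|^2),$$
and so $|\Phi_t(x)|\leq\max\{1,|x|\}$. In particular, the flow exists on all of $[0,T]\times\R^n$ and maps $RB$ into itself. Each $\Phi_t$ is a diffeomorphism onto its image and commutes with $G$. Set $\Phi=\Phi_T$ and $\lambda=\lambda_T$. The first property in the theorem is then \eqref{eq:polar}.

Let $A\subset RB$ be Borel. Integrating \eqref{eq:jacobian} over $[0,T]\times A$ and changing variables, we get
$$\int_Ae^{-U_0^\delta}dx=\int_{\Phi(A)}e^{-U_T^\delta}dx+\int_0^T\int_{\Phi_t(A)}\RR[U^\delta]\,e^{-U^\delta}dx\,dt.$$
By \eqref{eq:first}, \eqref{eq:third}, \eqref{eq:centered} and \eqref{eq:second}, in this order,
$$\mu(A)\leq\int_{\Phi(A)}e^{-U_T^\delta}dx+\frac{3\epsilon}{4}\leq\phi_T(0)\vol_n(\Phi(A))+\frac{3\epsilon}{4}\leq\vol_n(\Phi(A))+\epsilon.\qedhere$$
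\end{proof}

\section{Blaschke-Santal\'o Inequalities for Measures}
\label{s:santalo}
\begin{proof}[Proof of Theorem~\ref{t:santalo}]
We may assume $\mu\neq0$. The affine hull $E$ of the support of $\mu$ is $G$-invariant. Its point nearest to the origin is fixed by $G$, so $E$ is a linear subspace. The case $E=\{0\}$ is trivial. Otherwise $G$ acts on $E$ as a centering group, and $(K\cap E,L\cap E)$ is a polar pair in $E$. We may therefore assume that $\mu$ has density. The interior of its support is convex and $G$-invariant, so it contains the origin. Thus $\mu(B)>0$, and we normalize so that $\mu(B)=\kappa_n$. Intersecting $K$ and $L$ with $RB$, where eventually $R\to\infty$, and passing to closures, we may also assume that $K$ and $L$ are compact subsets of $RB$.

Given $\epsilon>0$, take $\Phi$ from Theorem~\ref{t:transport}. Then $(\Phi(K),\Phi(L))$ is a polar pair of compact, $G$-invariant sets. If $\Phi(K)$ has positive volume, its convex hull $C$ is a convex body. The centroid of $C$ is fixed by $G$, and so is the origin. Since $\Phi(L)\subset C^\circ$, inequality \eqref{eq:santalo} gives
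$$(\mu(K)-\epsilon)_+\,(\mu(L)-\epsilon)_+\leq\vol_n(\Phi(K))\,\vol_n(\Phi(L))\leq\kappa_n^2=\mu(B)^2.$$
The same bound is trivial if $\Phi(K)$ has volume zero. Letting $\epsilon\to0$ proves the inequality.

Now let $\mu$ have density $e^{-V}$ with $V:\R^n\to\R$ convex, and define
$$\underline V(x)=\max\{V(y)+\ip{p}{x-y}:y\in B,\ p\in\partial V(y)\}.$$
The maximum is over a compact set. The function $\underline V$ is convex and $G$-invariant, it satisfies $\underline V\leq V$, and it equals $V$ on $B$. Applying the inequality just proved to the density $e^{-\underline V}$, we obtain
\begin{equation}
\label{eq:improved}
\int_Ke^{V-\underline V}d\mu\int_{K^\circ}e^{V-\underline V}d\mu\leq\mu(B)^2
\end{equation}
for every $G$-invariant $K\in\conbod_0$. If $V$ is strictly convex, then $V>\underline V$ outside of $B$. The equality $\mu(K)\mu(K^\circ)=\mu(B)^2$ then forces both $K\subset B$ and $K^\circ\subset B$, that is, $K=B$. The converse is clear.
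\end{proof}

When the convexity of $V$ is quantified, \eqref{eq:improved} becomes a stability estimate that does not depend on the dimension.

\begin{corollary}
\label{cor:stability}
Let $\mu$ have density $e^{-V}$, where $V:\R^n\to\R$ is even and $V-c|x|^2/2$ is convex for some $c>0$. If a symmetric $K\in\conbod_0$ satisfies $\mu(K)\mu(K^\circ)\geq e^{-\delta}\mu(B)^2$, then
$$\frac{1}{\mu(K)}\int_K(|x|-1)_+^2\,d\mu+\frac{1}{\mu(K^\circ)}\int_{K^\circ}(|x|-1)_+^2\,d\mu\leq\frac{2\delta}{c}.$$
\end{corollary}
\begin{proof}
For $y\in B$ and $p\in\partial V(y)$, one has $V(x)\geq V(y)+\ip{p}{x-y}+c|x-y|^2/2$. Hence $V-\underline V\geq c(|x|-1)_+^2/2$. Insert this into \eqref{eq:improved} and use Jensen's inequality.
\end{proof}

We pass to functions by the level set method (compare \cite{AKM04,Ball86,FM07}). It rests on the multiplicative form of the one-dimensional Pr\'ekopa-Leindler inequality: for non-negative, measurable functions on $(0,\infty)$,
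\begin{equation}
\label{eq:PL}
\alpha(s)\beta(t)\leq\gamma(\sqrt{st})^2\ \text{ for all }s,t>0\quad\Longrightarrow\quad\int_0^\infty\alpha\int_0^\infty\beta\leq\left(\int_0^\infty\gamma\right)^2.
\end{equation}
The choice $\rho(r)=e^{-r/2}$ below recovers Klartag's inequality \eqref{eq:klartag}, while $\rho=\chi_{(0,1]}$ recovers the inequality for sets.

\begin{theorem}[Functional Form]
\label{t:functional}
Let $G$ be a centering group, let $\mu$ be a $G$-invariant, log-concave measure with density, and let $\rho:(0,\infty)\to[0,\infty)$ be non-increasing. Suppose that the $G$-invariant Borel functions $f,g\geq0$ satisfy
$$f(x)g(y)\leq\rho(\ip{x}{y})^2\qquad\text{whenever }\ip{x}{y}>0.$$
Then
$$\int f\,d\mu\int g\,d\mu\leq\left(\int\rho(|x|^2)\,d\mu(x)\right)^2.$$
\end{theorem}
\begin{proof}
By monotone convergence, we may assume that $f$ and $g$ have bounded support. Fix $s,t>0$ and let $\tau=\sup\{r>0:\rho(r)>\sqrt{st}\}$, with $\sup\emptyset=0$. If $f(x)>s$ and $g(y)>t$, then $\ip{x}{y}\leq\tau$. For every finite $r>\tau$, the sets $r^{-1/2}\{f>s\}$ and $r^{-1/2}\{g>t\}$ thus form a polar pair. Theorem~\ref{t:santalo}, applied to the measure $A\mapsto\mu(\sqrt rA)$, gives
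$$\mu(\{f>s\})\,\mu(\{g>t\})\leq\mu(\sqrt rB)^2.$$
Letting $r\to\tau$ and using that $\mu$ has density, we get
$$\mu(\{f>s\})\,\mu(\{g>t\})\leq\mu\left(\{x:\rho(|x|^2)>\sqrt{st}\}\right)^2.$$
This bound is trivial when $\tau=\infty$. Now apply \eqref{eq:PL}.
\end{proof}

It follows that the inequality holds for two further classes of measures. The first contains the rotationally invariant measures studied in \cite{CR23,LLT24}. The second contains the $\alpha$-homogeneous densities $\|x\|_Q^{\alpha-n}$ with $0<\alpha\leq n$.

\begin{corollary}
\label{cor:classes}
Let $w:(0,\infty)\to(-\infty,\infty]$ be non-decreasing, with $t\mapsto w(e^t)$ convex. Suppose that $\mu$ has one of the following densities:
\begin{enumerate}
\item $e^{-w(|x|)}\phi(x)$, where $\phi$ is even and log-concave;
\item $e^{-w(\|x\|_Q)}$, where $Q\in\conbod_0$ is symmetric.
\end{enumerate}
Then $\mu(K)\mu(K^\circ)\leq\mu(B)^2$ for every symmetric $K\in\conbod_0$.
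\end{corollary}
\begin{proof}
For $\ip{x}{y}>0$, the hypotheses on $w$ give
\begin{equation}
\label{eq:wconvex}
w(|x|)+w(|y|)\geq2w\left(\sqrt{|x||y|}\right)\geq2w\left(\sqrt{\ip{x}{y}}\right).
\end{equation}
In the first case, apply Theorem~\ref{t:functional} to the measure $\phi\,dx$, with
$$f=\chi_Ke^{-w(|\cdot|)},\qquad g=\chi_{K^\circ}e^{-w(|\cdot|)},\qquad\rho(r)=\chi_{(0,1]}(r)e^{-w(\sqrt r)}.$$

In the second case, let $r,r'>0$. Theorem~\ref{t:santalo}, for the body $\sqrt{r'/r}\,K$ and for volume restricted to $\sqrt{rr'}Q$, gives
$$\vol_n(K\cap rQ)\,\vol_n(K^\circ\cap r'Q)\leq\vol_n(B\cap\sqrt{rr'}Q)^2.$$
Let $Q_s$ be the set where the density of $\mu$ exceeds $s$. If $e^{-w(r)}>s$ and $e^{-w(r')}>t$, then $e^{-w(\sqrt{rr'})}>\sqrt{st}$. Taking the supremum over such $r$ and $r'$, we obtain
$$\vol_n(K\cap Q_s)\,\vol_n(K^\circ\cap Q_t)\leq\vol_n(B\cap Q_{\sqrt{st}})^2,$$
and \eqref{eq:PL} completes the proof.
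\end{proof}

\begin{remark}
It does not suffice for the density to be even with convex level sets. On the line, the density $1+2\chi_{[-1/2,1/2]}$ and the body $K=[-2,2]$ give $\mu(K)\mu(K^\circ)=18$, whereas $\mu(B)^2=16$.
\end{remark}

\begin{remark}
Theorem~\ref{t:functional} contains the strong (B)-theorems of \cite{CFM04,CR23}. Let $\nu$ have density $e^{-w(|x|)}$ with $w$ as above, let $T\in\conbod_0$ be symmetric, and let $A$ be a symmetric matrix. Take $\mu$ to be volume restricted to $T$, and set $f(x)=e^{-w(|e^Ax|)}$ and $g(y)=e^{-w(|e^{-A}y|)}$. By \eqref{eq:wconvex}, the theorem applies with $\rho(r)=e^{-w(\sqrt r)}$, and it gives $\nu(e^AT)\,\nu(e^{-A}T)\leq\nu(T)^2$.
\end{remark}

\section{Applications to Random Polytopes and Affine Surface Area}
\label{s:app}
The map in Theorem~\ref{t:transport} does not depend on the sets to which it is applied. It therefore also transfers statements about random sets. We recall the following stochastic form of \eqref{eq:santalo}. It is obtained from the main result of \cite{CFPP15} by scaling, with volume restricted to $rB$ as the radially decreasing measure.

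\begin{proposition}[Cordero-Erausquin, Fradelizi, Paouris and Pivovarov \cite{CFPP15}]
\label{p:CFPP}
Let $Y_1,\dots,Y_N$ be independent random vectors in $\R^n$ with densities bounded by $1/v$. Let $Z_1,\dots,Z_N$ be independent and uniformly distributed in the centered Euclidean ball of volume $v$. Then, for every $r>0$,
$$\E\,\vol_n\left(\{\pm Y_1,\dots,\pm Y_N\}^\circ\cap rB\right)\leq\E\,\vol_n\left(\{\pm Z_1,\dots,\pm Z_N\}^\circ\cap rB\right).$$
\end{proposition}

\begin{theorem}[Random Weighted Blaschke-Santal\'o Inequality]
\label{t:random}
Let $\mu$ be an even, log-concave measure with density, normalized so that $\mu(B)=\kappa_n$. Let $X_1,\dots,X_N$ be independent random vectors whose densities with respect to $\mu$ are bounded by $1/v$, and let $Z_1,\dots,Z_N$ be as above. Then
$$\E\,\mu\left(\{\pm X_1,\dots,\pm X_N\}^\circ\right)\leq\E\,\vol_n\left(\{\pm Z_1,\dots,\pm Z_N\}^\circ\right).$$
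\end{theorem}
\begin{proof}
Fix $R\geq r\geq1$ and $\epsilon>0$, and take $\Phi$ from Theorem~\ref{t:transport} with $G=\{\pm I\}$. The map $\Phi$ is odd, preserves polar pairs, and maps $rB$ into itself. Hence
\begin{equation}
\label{eq:random}
\mu\left(\{\pm X_i\}_i^\circ\cap rB\right)\leq\vol_n\left(\{\pm\Phi(X_i)\}_i^\circ\cap rB\right)+\epsilon.
\end{equation}
For every Borel set $D$,
$$\mathbb{P}(\Phi(X_i)\in D)\leq\frac{\mu(\Phi^{-1}(D)\cap RB)}{v}+\mathbb{P}(X_i\notin RB)\leq\frac{\vol_n(D)}{v}+\epsilon',$$
where $\epsilon'=\epsilon/v+\max_i\mathbb{P}(X_i\notin RB)$. So the minimum of the law of $\Phi(X_i)$ and the measure $\vol_n/v$ has mass at least $1-\epsilon'$. We complete this minimum to a probability measure that is still bounded by $\vol_n/v$. In this way we obtain independent random vectors $Y_i$ with densities bounded by $1/v$, coupled to the $X_i$ so that $\mathbb{P}(Y_i\neq\Phi(X_i))\leq\epsilon'$. Taking expectations in \eqref{eq:random} and using Proposition~\ref{p:CFPP}, we find
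$$\E\,\mu\left(\{\pm X_i\}_i^\circ\cap rB\right)\leq\E\,\vol_n\left(\{\pm Z_i\}_i^\circ\right)+N\epsilon'\vol_n(rB)+\epsilon.$$
Let $\epsilon\to0$, then $R\to\infty$, and finally $r\to\infty$.
\end{proof}

If the $X_i$ are distributed according to the normalized restriction of $\mu$ to a symmetric body $K$, we may take $v=\mu(K)$. Then $K^\circ\subset\{\pm X_i\}_i^\circ$, while the right-hand side in Theorem~\ref{t:random} tends to $\kappa_n^2/v$ as $N\to\infty$. Thus Theorem~\ref{t:random} strengthens the affirmative answer to Question~\ref{q:main}.

Our last application is a sharp affine isoperimetric inequality for measures. For a density $\phi$, set $\bar\phi(x)=\int_0^1t^{n-1}\phi(tx)\,dt$. If $K\in\conbod_0$ is of class $C^2_+$ with curvature function $f_K$, then the weighted volume formula (see \cite[Section 2]{KL23}) and polar coordinates give
$$\mu(K)=\int_{\s^{n-1}}h_Kf_K\,\bar\phi(\nabla h_K)\,du,\qquad\mu(K^\circ)=\int_{\s^{n-1}}h_K^{-n}\,\bar\phi\left(\frac{u}{h_K}\right)du.$$
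The Cauchy-Schwarz inequality and Theorem~\ref{t:santalo} now yield the following. For Lebesgue measure, it is the case $p=n$ of Lutwak's $L^p$ affine isoperimetric inequality \cite{LE96}.

\begin{corollary}
Let $\mu$ have an even, log-concave density $\phi$, and let $K\in\conbod_0$ be symmetric and of class $C^2_+$. Then
$$\int_{\s^{n-1}}\left(h_K^{1-n}f_K\,\bar\phi(\nabla h_K)\,\bar\phi\left(\frac{u}{h_K}\right)\right)^{1/2}du\leq\mu(B).$$
Equality holds for $K=B$. If $-\log\phi$ is finite and strictly convex, it holds for no other $K$.
\end{corollary}

\end{document}
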